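# Edge degeneracies classify translation-invariant gapped spin chains, without frustration-freeness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bachmann and Ogata showed that the number of edge modes is the complete invariant of the $C^1$-classification of parent Hamiltonians of primitive matrix product states. We prove the corresponding classification, with asymptotically degenerate low-lying levels, for all translation-invariant finite-range chains with a unique gapped bulk ground state. The complete invariant is the pair of left and right edge degeneracies. The connecting paths have bounded range and are invariant under one-site translations. They use neither blocking nor ancillas. We also prove that the gap of every such chain is stable, and that all these chains form a single bulk phase.

## 1. Results

Fix $n\ge2$. Let $\mathcal A$ be the quasi-local algebra of the chain $\mathbb Z$ with on-site space $\mathbb C^n$, with subalgebras $\mathcal A_S$ and translations $\tau_x$. Let $\mathcal J_m$ be the real vector space of translation-invariant interactions that vanish on sets of diameter greater than $m$, and let $\mathcal J=\bigcup_m\mathcal J_m$. Put
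$$H_N(\Phi)=\sum_{X\subset[1,N]}\Phi(X),\qquad \delta_\Phi(A)=\sum_X[\Phi(X),A].$$
A state $\omega$ is a *ground state* if $\omega(A^*\delta_\Phi(A))\ge0$ for all local $A$. It is *gapped*, with gap $\gamma>0$, if
$$\omega(A^*\delta_\Phi(A))\ge\gamma\big(\omega(A^*A)-|\omega(A)|^2\big).$$
We study the class
$$\mathcal U=\{\Phi\in\mathcal J:\ \Phi\text{ has exactly one translation-invariant ground state, and it is gapped}\}.$$
We write $\lambda_1(T)\le\lambda_2(T)\le\dots$ for the min–max values of an operator $T$ that is bounded below.

**Definition.** Two interactions are *$C^1$-equivalent* if they are joined by a continuous, piecewise $C^1$ path $\Phi_t$ in some $\mathcal J_m$ with the following property. There are $\gamma>0$ and $\varepsilon_N\to0$ such that, for all large $N$ and all $t$,
$$\operatorname{spec}H_N(\Phi_t)-\lambda_1(H_N(\Phi_t))\subset[0,\varepsilon_N]\cup[\gamma,\infty).$$

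This is Ogata's type II version [O3] of the definition in [BO], with energies measured from the ground state energy.

**Theorem A (open chains).**

(a) For each $\Phi\in\mathcal U$ there are integers $d_\pm(\Phi)\ge1$ such that, with $d=d_-d_+$,
$$\lambda_d(H_N)-\lambda_1(H_N)\to0,\qquad \liminf_N\big(\lambda_{d+1}(H_N)-\lambda_1(H_N)\big)>0 .$$
Consider the states supported on the $d$ lowest eigenvectors of $H_N$. Their weak\* limit points on $\mathcal A_{>0}$ form a set affinely isomorphic to the state space of $M_{d_+}(\mathbb C)$. The same holds for the chains $(-N,0]$, with $\mathcal A_{\le0}$ and $d_-$.

(b) Two elements of $\mathcal U$ are $C^1$-equivalent if and only if they have the same pair $(d_-,d_+)$. The path can then be chosen in $\mathcal U$. Every pair of positive integers occurs.

**Theorem B (bulk).**

(a) The set $\mathcal U\cap\mathcal J_m$ is open in $\mathcal J_m$, and the gap is locally bounded below on it. Each $\Phi\in\mathcal U$ has exactly one ground state.

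(b) Any two elements of $\mathcal U$ are joined by a piecewise linear, uniformly gapped path in $\mathcal U\cap\mathcal J_m$, for some $m$.

### Previous results

- Bachmann and Ogata [BO] classified the parent Hamiltonians of [FNW], for which $d_-=d_+$ is the bond dimension. See also Szehr and Wolf [SW], and Bachmann and Nachtergaele [BN] for a family with asymmetric edges.
- Ogata [O2, O3] proved that $(d_-,d_+)$ is the complete type II invariant for a larger frustration-free class. It is defined by five conditions [A1]–[A5] and an additional non-degeneracy condition. In [O3] she also proved bulk connectedness for frustration-free interactions with a unique gapped ground state and bounded finite-volume degeneracy.
- Michalakis and Zwolak [MZ] proved stability of the gap for frustration-free models with local gaps and local topological order.
- De Roeck, Fraas and Carvalho [DFC] proved that every pure gapped ground state of a finite-range chain is the image of a product state under a quasi-local evolution. Conjugating a trivial Hamiltonian by that evolution gives, in general, a path that has infinite range and is not translation invariant. It does not control the open chains $H_N(\Phi)$.

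### What is new

Theorems A and B remove frustration-freeness, matrix product structure, bounded degeneracy and all hypotheses on the edges. Finiteness of $d_\pm$ and the gap of the open chains are conclusions.

The class $\mathcal U$ contains the classes of [BO, O2, O3]. For the bulk class of [O3] this holds by definition. In the other classes $\Phi\ge0$, the $H_N$ have nonzero kernels and a uniform gap, and exactly one state $\omega$ of $\mathcal A$ vanishes on all $\Phi(X)$. Then $\omega$ is pure, and it is the only invariant state of minimal energy density. The kernel of its GNS Hamiltonian consists of zero-energy vectors, so it is one-dimensional. The gap passes to the strong resolvent limit.

There are two differences from the earlier formulations.

1. [BO, O3] take positive interactions and an energy window independent of $N$. Together these conventions force frustration-freeness, so we drop them. Our paths need not be frustration-free.
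2. [BO] obtains exact degeneracy ($\varepsilon_N=0$) and an explicit range. We obtain exact degeneracy only when $d_-=d_+=1$, and our range is not explicit.

## 2. Tools

A pure state is *split* if its GNS space factorizes as $\mathcal H_-\otimes\mathcal H_+$, with $\mathcal A_{\le0}$ and $\mathcal A_{>0}$ acting irreducibly on the two factors. The same then holds at every cut. We write $\rho_1\ge\rho_2\ge\dots$ for the Schmidt weights of the GNS vector. We use the following known facts.

**(F1)** A gapped ground state of a finite-range interaction is pure and split [M]. It satisfies
$$|\omega(AB)-\omega(A)\omega(B)|\le Ce^{-ar}\|A\|\|B\|\qquad(A\in\mathcal A_{\le0},\ B\in\mathcal A_{>r}).\tag{C}$$
This is the clustering theorem in the form of [NS], whose constant depends only on the boundaries of the supports.

**(F2)** A translation-invariant state is a ground state of $\Phi\in\mathcal J$ if and only if it minimizes the energy density [BR, Theorem 6.2.58].

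**(F3)** A tuple of $D\times D$ matrices $B_i$ is *primitive* if its words of some fixed length span $M_D(\mathbb C)$. Equivalently, the normalized powers of $X\mapsto\sum B_iXB_i^*$ converge to a rank-one map with strictly positive left and right eigenvectors. If also $\sum B_iB_i^*=1$, the associated matrix product state is pure and split. Its Schmidt weights are the eigenvalues of the invariant density matrix [FNW, BO].

**(F4)** (Spectral flow [BMNS].) For each $g>0$ there is a real function $F_g$, with all absolute moments finite, with the following property. Let $H(s)$ be a $C^1$ path of Hermitian matrices. Let $P(s)$ project onto a fixed number of lowest eigenvalues, separated from the others by at least $g$. Then $P(s)=U(s)P(0)U(s)^*$, where $U(0)=1$ and
$$U'(s)=i\Big(\int F_g(t)e^{itH(s)}H'(s)e^{-itH(s)}dt\Big)U(s).$$

**The cut operator.** Let $\Phi\in\mathcal U$, with GNS Hamiltonian $H$. Let $V$ be the sum of the terms $\Phi(X)$ that meet both half-chains. Then $T=H-V$ generates the decoupled dynamics of the two half-chains. By (F1),
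$$T=H_-\otimes1+1\otimes H_+ ,$$
where $H_\pm$ generate the half-chain dynamics and are unique up to additive constants.

**Almost local observables.** Let $\omega_0$ be the product state of the basis vector $|0\rangle$, with GNS space $\mathcal H_0$ and vector $\Omega_0$. Put
$$q_x=1-|0\rangle\langle0|_x,\qquad \mathcal N_S=\sum_{x\in S}q_x,\qquad \mathcal N=\mathcal N_{\mathbb Z}.$$
Let $E_S:\mathcal A\to\mathcal A_S$ apply $\omega_0$ to the sites outside $S$, and set
$$\|A\|_{x,p}=\|A\|+\sup_{r\ge0}(1+r)^p\|A-E_{[x-r,x+r]}A\|.$$
We call $A$ *almost local* if these norms are finite for all $p$. Sets bounded in $\|\cdot\|_{x,1}$ are precompact in norm. Also
$$\|A\|_{x,p}\le C\|A\|^{1/2}\|A\|_{x,2p}^{1/2}.\tag{1}$$

A *density* is a family $h=(h_x)_{x\in\mathbb Z}$ of self-adjoint elements with $\|h\|_p=\sup_x\|h_x\|_{x,p}<\infty$ for all $p$. Densities form a Fréchet space $\mathfrak D$. Put $\delta_h=\sum_x[h_x,\cdot]$. An interaction $\Phi\in\mathcal J$ has the density $h^\Phi_x=\sum_{\min X=x}\Phi(X)$.

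We use the following Lieb–Robinson estimates; see [BTW, Section 2]. The norms there use tracial conditional expectations and are equivalent to ours.

**(L1)** For each $p$ there are $p'$ and $C$ with $\|\delta_h(A)\|_{x,p}\le C\|h\|_{p'}\|A\|_{x,p'}$.

**(L2)** A bounded, piecewise continuous path $h(t)$ in $\mathfrak D$ generates automorphisms by $\partial_t\beta_t=\beta_t\circ i\delta_{h(t)}$, $\beta_0=\mathrm{id}$. They satisfy $\|\beta_t^{\pm1}(A)\|_{x,p}\le b_p(|t|)\|A\|_{x,p}$. Here $b_p$ grows at most polynomially and depends only on the bounds on $h$.

Duhamel's formula and dominated convergence also give the following.

**(L3)** If uniformly bounded generators converge in norm for each $x$ and $t$, then their automorphisms and the inverses converge pointwise.

A *frame* is an automorphism $\alpha$ with $\|\alpha^{\pm1}(A)\|_{x,p}\le C_p\|A\|_{x,p}$ for all $x$ and $p$. A family of frames is *uniform* if it has common constants $C_p$. Frames form a group, and they act on densities termwise. We call $\alpha$ a *frame for* the state $\omega_0\circ\alpha$.

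## 3. Coercivity and stability

The main point of this section is that a gapped chain satisfies $H\ge c\mathcal N$ in any frame for its ground state. This inequality replaces frustration-freeness.

Call $k\in\mathfrak D$ *stationary* if $\omega_0\circ\delta_k=0$.

**Lemma 1.** Let $k$ be stationary. There are self-adjoint $\Psi(I)\in\mathcal A_I$, indexed by finite intervals and linear in $k$, such that $\delta_k=\sum_I[\Psi(I),\cdot]$ on local observables and
$$\|\Psi(I)\|\le C\|k\|_5|I|^{-4},\qquad \pm\Psi(I)\le\|\Psi(I)\|\,\mathcal N_I .$$
Moreover, $E_S\Psi(I)=0$ if $S$ misses an endpoint of $I$.

*Proof.* For $I=[a,b]$ put $\Delta_I=E_I(1-E_{\{a\}^c})(1-E_{\{b\}^c})$. If $S$ misses $a$ or $b$, then $E_S\Delta_I=\Delta_IE_S=0$. For a finite interval $J$ we have $E_J=\omega_0(\cdot)1+\sum_{I\subset J}\Delta_I$.

Set $\Psi(I)=\sum_x\Delta_Ik_x$. We have
$$\|\Delta_Ik_x\|\le C\|k\|_5\big(1+\max(|x-a|,|x-b|)\big)^{-5}.$$
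This gives the norm bound and the formula for $\delta_k$.

Put
$$K_J=\sum_{I\subset J}\Psi(I)=\sum_x\big(E_Jk_x-\omega_0(k_x)\big).\tag{2}$$
For $A\in\mathcal A_J$ we have $\omega_0([K_J,A])=\omega_0(\delta_kA)=0$. Also $\omega_0(K_J)=0$. Hence $K_J\Omega_0=0$, and induction on $|I|$ gives $\Psi(I)\Omega_0=0$. The operator inequality follows, because $\mathcal N_I\ge1$ on the orthogonal complement of the vacuum of $I$. ∎

We call $K=\sum_I\Psi(I)$ the *form* of $k$. Its domain is $\operatorname{Dom}\mathcal N^{1/2}$, and
$$\langle A\Omega_0,KA\Omega_0\rangle=\omega_0(A^*\delta_k(A))$$
for almost local $A$. For any interval $J$, finite or not, $K_J=\sum_{I\subset J}\Psi(I)$ is the compression of $K$ to the vectors that are vacuum outside $J$.

The terms crossing the cut between $y$ and $y+1$ are controlled by the uniformly bounded positive operators $Y_y=\sum_{I\ni y,y+1}\|\Psi(I)\|\mathcal N_I$. Lemma 1 gives
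$$\pm K\le C\|k\|_5\,\mathcal N,\qquad \sum_yY_y\le C\|k\|_5\,\mathcal N.\tag{3}$$

**Definition.** A density $h$ is *coercive with state $\omega$* if there is a frame $\alpha$ for $\omega$ such that $\alpha(h)$ is stationary and its form satisfies $K\ge c\mathcal N$ for some $c>0$.

Write $\mathcal E_h(A)=\omega(A^*\delta_h(A))$. The condition says that $\omega\circ\delta_h=0$ and $\mathcal E_h\ge c\,\mathcal E_{\alpha^{-1}(q)}$. If $\alpha'$ is another frame for $\omega$, then $\alpha\alpha'^{-1}(q)$ is stationary. By (3),
$$\mathcal E_{\alpha'^{-1}(q)}\le C\|\alpha\alpha'^{-1}(q)\|_5\ \mathcal E_{\alpha^{-1}(q)}.\tag{4}$$
So coercivity does not depend on the frame. In particular, *the coercive densities with a given state form a convex set.*

**Lemma 2.** If $h$ is coercive with state $\omega$ and constant $c$, then $\omega$ is its only ground state, and $\omega$ has gap $c$.

*Proof.* The gap follows from $\mathcal N\ge1-|\Omega_0\rangle\langle\Omega_0|$.

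Let $\varphi$ be a ground state of $k=\alpha(h)$, and let $J=(x,y]$. Sum the ground state inequality over $A_i=|0\cdots0\rangle\langle i|\in\mathcal A_J$, where $i$ runs over a basis. Since $\sum_iA_i^*BA_i=E_{J^c}B$, we get $\sum_I\varphi(E_{J^c}\Psi(I)-\Psi(I))\ge0$. Hence
$$c\,\varphi(\mathcal N_J)\le\varphi(K_J)\le2\varphi(Y_x+Y_y).$$
The right side is bounded, so $\sum_x\varphi(q_x)<\infty$. By (3), $\varphi(Y_y)\to0$ as $|y|\to\infty$. Letting $J\uparrow\mathbb Z$ gives $\varphi(q_x)=0$ for all $x$. Thus $\varphi=\omega_0$. ∎

**Proposition 3.** If $\Phi\in\mathcal U$ and its invariant ground state $\omega$ has a frame $\alpha$, then $h=h^\Phi$ is coercive.

*Proof.* The density $k=\alpha(h)$ is stationary. For finite $J$, the gap gives $K_J\ge\gamma$ on the orthogonal complement of the vacuum of $J$.

*Step 1. For each $\eta>0$ there is $a>0$ such that $K_J\ge a(\mathcal N_J-\eta|J|)$ for all sufficiently long $J$.*

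Suppose not. Then there are intervals $J_j$ with $|J_j|\to\infty$, and states $\psi_j=\psi_j\circ E_{J_j}$, such that
$$\psi_j(\mathcal N_{J_j})>\eta|J_j|,\qquad 0\le\psi_j(K_{J_j})\le|J_j|/j .$$
Put $\varphi_j=|J_j|^{-1}\sum_{x\in J_j}\psi_j\circ\alpha\circ\tau_x$. The terms with $x\notin J$ in (2) have bounded total norm, so $\varphi_j(h_0)\to\omega(h_0)$. Every limit point of $\varphi_j$ is therefore translation invariant and minimizes the energy density. By (F2) and uniqueness, $\varphi_j\to\omega$.

The positive elements $b_x=\tau_{-x}\alpha^{-1}(q_x)$ satisfy $\omega(b_x)=0$ and form a precompact set. Choose a finite $\eta/2$-net $\mathcal B$ among them. Then
$$\frac{\psi_j(\mathcal N_{J_j})}{|J_j|}=\frac1{|J_j|}\sum_{x\in J_j}\psi_j\alpha\tau_x(b_x)\le\frac\eta2+\sum_{b\in\mathcal B}\varphi_j(b)\longrightarrow\frac\eta2 .$$
This is a contradiction.

*Step 2.* Let $|J|=L$ be large. Both $K_J$ and $\mathcal N_J$ annihilate the vacuum. On its orthogonal complement,
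$$\mathcal N_J\le\eta L+K_J/a\le(\eta L/\gamma+1/a)K_J\le(2\eta L/\gamma)K_J .$$
Partition $\mathbb Z$ into intervals of length $L$, with cuts at $r+L\mathbb Z$. This gives
$$K\ge\frac{\gamma}{2\eta L}\mathcal N-\sum_{y\in r+L\mathbb Z}Y_y .$$
Average over $r=1,\dots,L$ and use (3):
$$K\ge\frac1L\Big(\frac\gamma{2\eta}-C\|k\|_5\Big)\mathcal N .$$
The bracket is positive if $\eta$ was chosen small enough. ∎

The next proof follows the spectral flow strategy of [BH, MZ].

**Proposition 4.** Let $\mathcal B\subset\mathfrak D$ be bounded and let $c>0$. There is $\varepsilon>0$ with the following property. Suppose that $k,v\in\mathcal B$, that $k$ is stationary with $K\ge c\mathcal N$, and that $\sup_x\|v_x\|\le\varepsilon$. Then there are uniform frames $\beta_s$, $|s|\le1$, with $\beta_0=\mathrm{id}$, such that:

1. $\beta_s(k+sv)$ is stationary, with form at least $c\mathcal N/2$;
2. $s\mapsto\beta_s(f(s))$ is $C^1$ in $\mathfrak D$ whenever $f$ is.

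*Proof.* Subtract scalars so that $\omega_0(k_x)=\omega_0(v_x)=0$. For a finite interval $J$ put
$$k^J_x=E_Jk_x,\qquad v_x^J=E_Jv_x,\qquad H^J(s)=\sum_x(k^J_x+sv^J_x)\in\mathcal A_J,$$
and define
$$d^J_x(s)=\int F_{c/4}(t)\,e^{itH^J(s)}v_x^Je^{-itH^J(s)}dt .$$
By (L2), $\|d^J(s)\|_p\le C_p\|v\|_p$, uniformly in $J$ and $s$.

The density $-d^J(s)$ generates $\beta^J_s=U(s)^*\,\cdot\,U(s)$, with $U$ defined by the equation in (F4). By (L1), (L2) and (1), the density $r^J=\beta^J_s(k^J+sv^J)-k^J$ satisfies $\|r^J\|_5\le C\varepsilon^{1/2}$. The constant depends only on $\mathcal B$ and $c$.

The matrix $H^J(0)=K_J$ has the vacuum as a simple ground state, with gap at least $c$. Suppose the ground state stays simple, with gap at least $c/4$, between $0$ and $s$. By (F4), the vacuum is the ground state of $\beta_s^J(H^J(s))$. Hence $r^J$ is stationary. By (2) and (3), for small $\varepsilon$,
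$$\beta^J_s(H^J(s))-\lambda_1(H^J(s))\ge(c-C\varepsilon^{1/2})\mathcal N_J\ge\tfrac c2\mathcal N_J.\tag{5}$$
So the gap at $s$ is in fact at least $c/2$. By continuity in $s$, (5) holds for all $|s|\le1$.

Let $J\uparrow\mathbb Z$. By (L3), $d^J(s)$ converges termwise to
$$d(s)=\int F_{c/4}(t)e^{it\delta_{k+sv}}(v)\,dt,$$
and $\beta^J_s$ converges to the flow $\beta_s$ generated by $-d(s)$. Stationarity and (5), tested on local observables, pass to the limit. This proves statement 1.

By Duhamel's formula, (L1) and (L2), $d(s)$ is continuous in $\mathfrak D$. Statement 2 now follows from the flow equation. ∎

## 4. Uniform frames

Let $\mathcal S(C,a)$ be the set of translation-invariant pure split states that satisfy (C) and
$$\sum_{j>D}\rho_j\le CD^{-a}\qquad(D\ge1).\tag{S}$$
These sets increase as $C$ increases and $a$ decreases. The next lemma is a form of Hastings' area law estimate [H].

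**Lemma 5.** The invariant ground state of any $\Phi\in\mathcal U$ lies in some $\mathcal S(C,a)$.

*Proof.* Only (S) needs proof. Let $\Omega$ be the GNS vector and $\psi$ its leading Schmidt product vector. Let $t$ be a centered Gaussian variable of variance $L$. Then
$$\mathbb E\,e^{itH}\psi=e^{-LH^2/2}\psi=\rho_1^{1/2}\Omega+O(e^{-L\gamma^2/2}).$$

The vector $e^{itT}\psi$ is a product vector. The unitary $e^{itH}e^{-itT}$ is generated by $e^{itT}Ve^{-itT}$. By the finite-range Lieb–Robinson bound, for $|t|\le L$ it is within $Ce^{-L}$ of a unitary in $\mathcal A_{[-CL,CL]}$. So $e^{itH}\psi$ is within $Ce^{-L}$ of a unit vector $\xi_t$ of Schmidt rank at most $e^{CL}$. Put $\xi_t=0$ for $|t|>L$, an event of probability at most $2e^{-L/2}$.

The average of $\lceil e^L\rceil$ independent copies of $\xi_t$ has mean square distance at most $e^{-L}$ from $\mathbb E\,\xi_t$. Thus $\Omega$ is within $Ce^{-cL}$ of a vector of Schmidt rank at most $e^{C'L}$, for every $L\ge1$. This is (S). ∎

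For a single gapped ground state, the existence of a frame is the theorem of [DFC]. We need uniformity over $\mathcal S(C,a)$, so we give a proof. The use of local cutting unitaries goes back to [KSY, DFC].

For a pure split state $\varphi$, let $m_\varphi(r)$ be the supremum over $x$ of the norm distance between $\varphi$ and $\varphi_{\le x}\otimes\varphi_{>x+r}$ on $\mathcal A_{\le x}\otimes\mathcal A_{>x+r}$.

**Lemma 6.** Let $\varphi$ be pure and split, with $m_\varphi(r)\le\eta$ and $\varphi(q_x)\le\epsilon$ for all $x$.

(a) At every cut, $\rho_1\ge1-r\epsilon-\eta$.

(b) Suppose $\rho_1\ge\lambda>0$ at every cut. Put $\theta=(\eta/\lambda)^{1/2}$ and $\kappa=(r\epsilon)^{1/2}+\theta$. There is a two-layer circuit $\beta$ with $\varphi\circ\beta(q_x)=O(\theta^2)$ for all $x$. Its gates act on $6r$ consecutive sites and are within $O(\kappa)$ of the identity. The implied constants are absolute.

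*Proof.* Let $\psi$ be the GNS vector.

(a) The reduced density matrices of $(x,x+r]$ and of its complement have the same norm, which is at least $1-r\epsilon$. The second one is within $\eta$ of $\rho_{\le x}\otimes\rho_{>x+r}$, whose norm is at most $\|\rho_{\le x}\|$.

(b) We use the following observation twice. If a unit vector is within $O(\theta)$ of a product vector across each of two cuts, then it is within $O(\theta)$ of a triple product of unit vectors. Indeed, the rank-one projections on the two outer factors commute, and each moves the vector by $O(\theta)$.

*Cutting unitaries.* Let $\psi_x=e\otimes f$ be the leading Schmidt vector at the cut $x$, so that $\psi_x=\rho_1^{-1/2}(|e\rangle\langle e|\otimes1)\psi$. Its restriction to $\mathcal A_{>x+r}$ is within $\eta/\lambda$ of that of $\varphi$. The same holds on $\mathcal A_{\le x-r}$. So the states of $\psi_x$ and $\psi$ differ by at most $3\theta^2$ outside $(x-r,x+r]$.

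By Uhlmann's theorem there is a unitary $w_x\in\mathcal A_{(x-r,x+r]}$ with $\|w_x\psi-\psi_x\|\le2\theta$. By (a), $\|w_x\psi-\psi\|=O(\kappa)$.

*Making them close to the identity.* Put $z=w_{x-2r}w_{x+2r}$, which commutes with $w_x$. By the observation, $z\psi=\xi\otimes\chi\otimes\xi'+O(\theta)$, where $\chi$ is a unit vector on $(x-2r,x+2r]$. Hence $\|w_x\chi-\chi\|=O(\kappa)$.

A rotation in the span of $\chi$ and $w_x\chi$ gives a unitary $R$ on this interval with $R\chi=w_x\chi$ and $\|R-1\|=O(\kappa)$. Put $u_x=z^*Rz\in\mathcal A_{(x-3r,x+3r]}$. Then
$$\|u_x-1\|=O(\kappa),\qquad u_x\psi=\psi_x+O(\theta).$$

*The circuit.* The first layer consists of the $u_x$ with $x\in6r\mathbb Z$. After this layer, the state on the block $(x,x+6r]$ is given by the vector $u_xu_{x+6r}\psi$. By the observation, this vector is within $O(\theta)$ of a triple product, with some middle factor $\chi'$ on the block. It is also within $O(\kappa)$ of $\psi$. So, up to a phase, $\chi'$ is within $O(\kappa)$ of the vacuum. The second layer rotates each $\chi'$ to the vacuum. ∎

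**Proposition 7.** The states in $\mathcal S(C,a)$ have a uniform family of frames.

*Proof.* All constants below depend only on $(C,a)$. Let $\varphi\in\mathcal S(C,a)$. By (S), $\rho_1\ge\lambda$ for some constant $\lambda\in(0,\frac12]$.

To estimate $m_\varphi(r)$, compress the left half-chain to its first $D$ Schmidt vectors. This changes the difference of the two states by at most $4(CD^{-a})^{1/2}$ in trace norm. By (C) and Kaplansky's theorem, each of the $D^2$ remaining blocks has trace norm at most $Ce^{-ar}$. Taking $D=\lceil e^{ar/4}\rceil$ gives $m_\varphi(r)\le C'e^{-a'r}$.

Let $r_j=100^jr_0$, with $r_0$ large and even. Put $\varphi_0=\varphi$ and $\varphi_{j+1}=\varphi_j\circ\beta_j$, where $\beta_j$ is the circuit of Lemma 6 at scale $r_j$. Circuits preserve purity and the split property.

The automorphism $\Gamma_j=\beta_0\circ\dots\circ\beta_{j-1}$ enlarges supports by less than $r_j/4$ on each side. Hence
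$$m_{\varphi_j}(r_j)\le\eta_j:=C'e^{-a'r_j/2}.$$
Inductively we may take $\epsilon_0=1$ and $\epsilon_{j+1}=O(\eta_j/\lambda)$. For large $r_0$, Lemma 6(a) gives $\rho_1\ge\frac12\ge\lambda$ at every cut of $\varphi_{j+1}$, so the induction continues. The gates of $\beta_j$ are within $Ce^{-cr_j}$ of the identity.

Write the gates as exponentials, and run $\beta_j$ in a time interval of length $2^{-j}$. The generators are bounded in $\mathfrak D$, since $2^jr_j^pe^{-cr_j}$ is bounded for each $p$. By (L2), the $\Gamma_j$ are uniform frames. By (L1), $\Gamma_j^{\pm1}(A)$ is a Cauchy sequence for each local $A$. So the limit $\Gamma$ is a frame with the same bounds.

Finally, $\varphi\circ\Gamma(q_x)=0$ for all $x$. Thus $\Gamma^{-1}$ is a frame for $\varphi$. ∎

**Proof of Theorem B(a).** By Lemma 5 and Propositions 7 and 3, $h^\Phi$ is coercive for every $\Phi\in\mathcal U$. Let $\alpha$ be a frame for its ground state. Apply Proposition 4 to $k=\alpha(h^\Phi)$ and $v=\alpha(h^{\Phi'-\Phi})$, for $\Phi'\in\mathcal J_m$ close to $\Phi$. Then apply Lemma 2. ∎

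## 5. Matrix product approximation with uniform correlation length

The frames of Section 4 break translation invariance. To restore it, we approximate by invariant matrix product states without leaving a fixed set $\mathcal S(C,a)$.

Call a tuple of matrices $(M_0,\dots,M_{n-1})$ *simple* if its transfer map $\mathsf F(Y)=\sum_iM_iYM_i^*$ satisfies
$$(\mathsf F/\mu)^r\to\mathsf P=\operatorname{Tr}(\sigma\,\cdot)\,z$$
for some $\mu>0$ and $\sigma,z\ge0$ with $\operatorname{Tr}\sigma z=1$. Such a tuple defines the invariant state
$$\varphi(|\mathbf i\rangle\langle\mathbf j|)=\mu^{-r}\operatorname{Tr}(\sigma M_{\mathbf i}zM_{\mathbf j}^*),\qquad M_{\mathbf i}=M_{i_1}\cdots M_{i_r}.\tag{6}$$
We need two properties of this state.

**(M1)** It is the state of a primitive tuple. Its Schmidt weights are the squared singular values of $z^{1/2}\sigma^{1/2}$.

To see this, restrict to $\operatorname{ran}z$, which the $M_i$ preserve, and pass to $B_i=\mu^{-1/2}z^{-1/2}M_iz^{1/2}$. Then compress to the range of the invariant density matrix $z^{1/2}\sigma z^{1/2}$, which the $B_i^*$ preserve. The state is unchanged, and (F3) applies.

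**(M2)** The left side of (C) is at most $4\|\mathsf P\|\,\|(\mathsf F/\mu)^r-\mathsf P\|\,\|A\|\|B\|$.

Indeed, $\varphi(AB)=\operatorname{Tr}(\sigma_A(\mathsf F/\mu)^r(z_B))$, where $A\mapsto\sigma_A$ and $B\mapsto z_B$ are positive maps sending $1$ to $\sigma$ and $z$. Also $\|\mathsf P\|=\|z\|\operatorname{Tr}\sigma$.

**Proposition 8.** Each $\omega\in\mathcal S(C,a)$ is a weak\* limit of states of simple tuples that all lie in one set $\mathcal S(C',a')$.

We truncate along the level sets of a Lyapunov operator. This adapts an idea from the perturbation theory of Markov and transfer operators; compare [KL].

*Proof.* **Step 1: an exact representation.** By translation invariance, $\mathcal H_+\cong\mathbb C^n\otimes\mathcal H_+$, where the first factor is site 1. Let $S_i\xi=|i\rangle\otimes\xi$. The density matrix $\rho$ of $\omega$ on $\mathcal H_+$ satisfies $\sum S_i^*\rho S_i=\rho$. So the $S_i^*$ preserve $\mathcal K=\overline{\operatorname{ran}\rho}$.

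From now on we work on $\mathcal K$. Put $B_i^*=S_i^*|_{\mathcal K}$ and $\mathsf E(X)=\sum B_iXB_i^*$. Then $\mathsf E(1)=1$ and $\omega(|\mathbf i\rangle\langle\mathbf j|)=\operatorname{Tr}\rho B_{\mathbf i}B_{\mathbf j}^*$. Taking $A$ of rank one in (C) gives
$$\|\rho^{1/2}\big(\mathsf E^r(X)-\operatorname{Tr}(\rho X)\big)\rho^{1/2}\|\le Ce^{-ar}\|X\|.\tag{7}$$

**Step 2: the Lyapunov operator.** Let $P_\ell=\mathbf 1(\rho\ge e^{-a\ell/6})$ and $Q_\ell=1-P_\ell$. Then $\operatorname{rank}P_\ell\le e^{a\ell/6}$. By (S) with $D=\lceil e^{a\ell/12}\rceil$, there is $s\in(0,a/6]$ such that $\operatorname{Tr}\rho Q_\ell\le Ce^{-3s\ell}$.

By (7), $\|P_{3\ell}\mathsf E^\ell(Q_\ell)P_{3\ell}\|\le Ce^{-3s\ell}$. For $0\le X\le1$ and a projection $P$ we have $X\le2PXP+2(1-P)$. Therefore
$$\mathsf E^\ell(Q_\ell)\le Ce^{-3s\ell}+2Q_{3\ell}.\tag{8}$$

Choose $\ell_0$ with $e^{s\ell_0}\ge2$, and define the closed form
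$$W=1+\sum_{\ell\ge\ell_0}\sum_{j=0}^{\ell-1}e^{s(\ell+j)}\mathsf E^j(Q_\ell).$$
Invariance of $\rho$ gives $\operatorname{Tr}\rho W<\infty$. In particular, $W$ is densely defined. Shifting the index $j$ gives
$$\mathsf E(W)=1+e^{-s}\Big(W-1-\sum_{\ell\ge\ell_0}e^{s\ell}Q_\ell+\sum_{\ell\ge\ell_0}e^{2s\ell}\mathsf E^\ell(Q_\ell)\Big).$$
Insert (8) and use $2e^{2s\ell}Q_{3\ell}\le e^{3s\ell}Q_{3\ell}$. This yields
$$\mathsf E(W)\le e^{-s}W+C.\tag{9}$$

Let $\Pi_w=\mathbf 1(W\le w)$ for $w\ge1$. If $\ell\ge\ell_0$ and $e^{s\ell}\ge w$, the ranges of $\Pi_w$ and $Q_\ell$ intersect trivially. Hence $\operatorname{rank}\Pi_w\le Cw^{a/(6s)}$.

**Step 3: truncation.** Put $Z=W^{-1/2}$. By (9), the operators $M_i^*=W^{1/2}B_i^*Z$ are bounded. Their transfer map satisfies
$$\mathsf F(ZXZ)=Z\mathsf E(X)Z,\qquad \mathsf F(1)\le e^{-s}+CZ^2 .$$
The operator $\sigma=W^{1/2}\rho W^{1/2}$ is trace class, and $\sum M_i^*\sigma M_i=\sigma$. So $\mathsf P=\operatorname{Tr}(\sigma\,\cdot)Z^2$ is a rank-one idempotent with $\mathsf P\mathsf F=\mathsf P$.

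Let $\mathsf F_w$ be the transfer map of the matrices $\Pi_wM_i\Pi_w$. We have $\mathsf F_w(1)\le e^{-s}+CZ^2$ and $\mathsf F_w(Z^2)\le Z^2$. Therefore, for all $w$ and $r$,
$$\mathsf F_w^r(1)\le e^{-sr}+CZ^2.\tag{10}$$
We claim that
$$\lim_{r\to\infty}\ \limsup_{w\to\infty}\|\mathsf F_w^{2r}-\mathsf P\|=0.\tag{11}$$

Let $\mathsf C_u(Y)=\Pi_uY\Pi_u$. By (10) and the Cauchy–Schwarz inequality for completely positive maps,
$$\|\mathsf F^r_w\|\le C,\qquad\|\mathsf F_w^r-\mathsf C_u\mathsf F_w^r\|\le C(e^{-sr}+1/u)^{1/2}.$$
So, up to an error of this size, $\mathsf F_w^{2r}$ equals $(\mathsf C_u\mathsf F_w^r\mathsf C_u)\mathsf F_w^r$. Since $\Pi_u$ has finite rank, we have the successive norm limits
$$\mathsf C_u\mathsf F_w^r\mathsf C_u\xrightarrow{w\to\infty}\mathsf C_u\mathsf F^r\mathsf C_u\xrightarrow{r\to\infty}\mathsf C_u\mathsf P\mathsf C_u\xrightarrow{u\to\infty}\mathsf P,$$
where the middle one follows from (7). Finally, $\mathsf P\mathsf F_w^r\to\mathsf P\mathsf F^r=\mathsf P$ in norm as $w\to\infty$, because $\sigma$ is trace class. This proves (11).

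**Step 4: uniform bounds.** By (11), we can fix $R$ with the following property for all large $w$. The spectrum of $\mathsf F_w^R$ lies inside the circles $|\zeta|=\frac14$ and $|\zeta-1|=\frac14$, and its resolvent is uniformly bounded on them. The Riesz projection $\mathsf P_w$ of the second circle has rank one.

So $\mathsf F_w$ has a single, simple eigenvalue $\mu_w$ of maximal modulus. It is positive by the Perron–Frobenius theorem. Moreover,
$$\|(\mathsf F_w/\mu_w)^r-\mathsf P_w\|\le C\,3^{-r/R}$$
uniformly in $w$. Thus the truncated tuples are simple, and by (M2) their states $\omega_w$ satisfy (C) uniformly.

Applying (11) with arbitrarily large powers shows that $\mu_w\to1$ and $\mathsf P_w\to\mathsf P$. Write $\mathsf P_w=\operatorname{Tr}(\sigma_w\,\cdot)z_w$ with $\operatorname{Tr}\sigma_w=\operatorname{Tr}\sigma$. Then $z_w\to Z^2$ in norm and $\sigma_w\to\sigma$ in trace norm. By (6), $\omega_w\to\omega$.

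It remains to check (S). For large $w$ we have $\mu_w\ge e^{-s/2}$, so (10) gives
$$z_w=\mu_w^{-r}\mathsf F_w^r(z_w)\le Ce^{sr/2}(e^{-sr}+Z^2).$$
Take $r=\lceil s^{-1}\log u\rceil$. Then $\|(1-\Pi_u)z_w(1-\Pi_u)\|\le Cu^{-1/2}$. So $z_w^{1/2}\sigma_w^{1/2}$ is within $Cu^{-1/4}$, in Hilbert–Schmidt norm, of $z_w^{1/2}\Pi_u\sigma_w^{1/2}$. The latter has rank at most $Cu^{a/(6s)}$. By (M1), this gives (S) uniformly in $w$. ∎

## 6. Proof of Theorem B(b)

Call two coercive translation-invariant densities *linked* if a piecewise linear path of such densities joins them. By convexity, two such densities with the same state are linked.

**Invariant parent densities.** Let $\varphi\in\mathcal S(C,a)$, with frame $\alpha$ from Proposition 7. The automorphisms $\alpha_y=\tau_{-y}\alpha\tau_y$ are frames for $\varphi$ with the same bounds. Consider the averages
$$g^{(L)}=\frac1L\sum_{y=1}^L\alpha_y^{-1}(q).$$
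They are bounded in $\mathfrak D$, and $\|\tau_1g^{(L)}_x-g^{(L)}_{x+1}\|\le2/L$. They satisfy $\varphi\circ\delta_{g^{(L)}}=0$, and (4) gives $\mathcal E_{g^{(L)}}\ge c\,\mathcal E_{\alpha^{-1}(q)}$.

Let $g^\varphi$ be a termwise limit along a subsequence. It is translation invariant and coercive with state $\varphi$. Its bounds and the constant $c$ depend only on $(C,a)$.

**Lemma 9.** If $\varphi_j\to\varphi$ weak\* in $\mathcal S(C,a)$, then $g^{\varphi_j}$ is linked to $g^\varphi$ for all large $j$.

*Proof.* Otherwise, pass to a subsequence along which none is linked to $g^\varphi$ and $g_0^{\varphi_j}$ converges in norm. The limit defines an invariant density $g$, and $\sup_x\|g_x-g_x^{\varphi_j}\|\to0$.

Let $\alpha_j$ be the frame of $\varphi_j$. Proposition 4 applies to $k=\alpha_j(g^{\varphi_j})$ and $v=\alpha_j(g-g^{\varphi_j})$, with $\varepsilon$ independent of $j$. So $g$ is coercive and is linked to $g^{\varphi_j}$ for large $j$.

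The ground state inequality passes to the limit, so $\varphi$ is a ground state of $g$. By Lemma 2, $\varphi$ is the state of $g$. Hence $g$ is linked to $g^\varphi$, a contradiction. ∎

**Linking to the product state.** Let $\Phi\in\mathcal U$ have ground state $\omega$. Then $h^\Phi$ is linked to $g^\omega$. By Proposition 8, (M1) and Lemma 9, it is linked to $g^\varphi$, where $\varphi$ is the state of a primitive tuple $B$.

We now use complex interpolation, as in [SW]. Let $B^0=(P,0,\dots,0)$, where $P$ is a rank-one projection. This tuple is simple, and its state is $\omega_0$. Put $B(\zeta)=(1-\zeta)B+\zeta B^0$.

Some minor formed from the words of a fixed length is a polynomial in $\zeta$ that is nonzero at $0$. So $B(\zeta)$ is primitive outside a finite set. Choose a path in $\mathbb C$ from $0$ to $1$ that avoids this set before its endpoint. All tuples along it are simple.

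By finite-dimensional perturbation theory, compactness, (M1) and (M2), their states form a continuous path in one set $\mathcal S(C,a)$. By Lemma 9, $g^\varphi$ is linked to $g^{\omega_0}$. Consequently $h^{\Phi_0}$ and $h^{\Phi_1}$ are linked for all $\Phi_0,\Phi_1\in\mathcal U$.

**Finite range.** Let $h(t)$ be the resulting path. Replace $h_x(t)$ by $E_{[x-R,x+R]}h_x(t)$. For large $R$ this leaves the endpoints unchanged. The truncated paths are piecewise linear and translation invariant, and they lie in one bounded subset of $\mathfrak D$. They converge to $h(t)$ in norm, uniformly in $x$ and $t$. By Proposition 4 and compactness of $[0,1]$, they are coercive for large $R$.

At each interior vertex, regard the truncated $h_x$ as an interaction term on $[x-R,x+R]$. Interpolate linearly between $\Phi_0$, these interactions and $\Phi_1$. The derivations are those of the truncated path, so Lemma 2 shows that the path lies in $\mathcal U$. Its gap is uniform by part (a). ∎

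## 7. The spectrum of open chains

Fix $\Phi\in\mathcal U$ and a frame $\alpha$ for its ground state. We realize the GNS representation on $\mathcal H_0$ by $A\mapsto\alpha(A)$. By (L1), the vectors $A\Omega_0$ with $A$ local form a core for $H$. So the form of $H$ is the form $K$ of $\alpha(h^\Phi)$, and $c\mathcal N\le K\le C\mathcal N$. The cut operator is $T=H-\alpha(V)$. Put $e=\lambda_1(T)$.

**Lemma 10.** The essential spectrum of $T$ lies in $[e+c,\infty)$.

*Proof.* Choose a self-adjoint $V'\in\mathcal A_{[-R,R]}$ within $\varepsilon$ of $\alpha(V)$. For $R\le y<R+L$,
$$K-V'\ge(K_{[-y,y]}-V')+K_{(-\infty,-y)}+K_{(y,\infty)}-Y_{-y-1}-Y_y .$$
The first bracket is a compression of $K-V'$, so it is at least $e-\varepsilon$. The next two terms sum to at least $c(1-P)$, where $P$ is the finite-rank projection onto the vectors that are vacuum outside $[-R-L,R+L]$.

Average over $y$, and use (3) together with $\mathcal N\le C(T-e+1)$. This gives
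$$(1+C/L)(T-e)\ge c(1-P)-2\varepsilon-C/L .$$
Apply the min–max principle, and let $L\to\infty$ and $\varepsilon\to0$. ∎

So $H_\pm$ have isolated lowest eigenvalues, with finite-dimensional eigenspaces $G_\pm$. We define
$$d_\pm(\Phi)=\dim G_\pm,\qquad d=d_-d_+,\qquad\gamma(\Phi)=\lambda_{d+1}(T)-\lambda_1(T)>0 .$$
We study $H_N$ through the doubly cut operator $T_N=H-\alpha(V)-\alpha(\tau_NV)$.

**Lemma 11.** Both $\lambda_1(T_N)$ and $\lambda_{d^2}(T_N)$ tend to $2e$, and $\liminf_N\lambda_{d^2+1}(T_N)\ge2e+\gamma(\Phi)$. The weak\* limit points of states supported on the $d^2$ lowest eigenvectors of $T_N$ are exactly the states supported on $G_-\otimes G_+$.

*Proof.* Write $\gamma=\gamma(\Phi)$ and fix $\varepsilon>0$. The operators $H-\alpha(\tau_xV)$ are unitarily equivalent under translation.

Choose local $A_1,\dots,A_d$ such that the vectors $\alpha(A_i)\Omega_0$ approximate an orthonormal basis of $G_-\otimes G_+$ in the graph norm of $H$. Let $F_x$ project onto the span of the vectors $E_{[x-R,x+R]}\alpha(\tau_xA_i)\Omega_0$. Put $V_x=E_{[x-R,x+R]}\alpha(\tau_xV)+e$.

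By (L1) and the frame bounds, we can choose the $A_i$ and then $R$ so that the following hold for all $x$. The projection $F_x$ is within $\varepsilon$ of the ground state projection of $H-\alpha(\tau_xV)$. The operator $V_x-e$ is within $\varepsilon$ of $\alpha(\tau_xV)$. Finally,
$$K-V_x\ge\gamma(1-F_x)-\varepsilon,\qquad F_x(K-V_x)F_x\le\varepsilon.\tag{12}$$

Let $R\le y<N-R$. Regard $F_0$ as a projection for the sites $\le y$, and $F_N$ as a projection for the sites $>y$. Their tensor product $F$ has rank $d^2$ and does not depend on $y$. Put
$$X_y=(K_{\le y}-V_0)+(K_{>y}-V_N).$$
Compressing (12) gives
$$X_y\ge\gamma(1-F)-2\varepsilon,\qquad FX_yF\le2\varepsilon .$$
Also $\pm(T_N-2e-X_y)\le Y_y+2\varepsilon$.

Average over $y$. By (3), for large $N$ the average of $Y_y$ is at most $C\mathcal N/N\le C(T_N-2e+C)/N$. Hence, as $N\to\infty$,
$$T_N-2e\ge\gamma(1-F)-4\varepsilon-o(1),\qquad F(T_N-2e)F\le4\varepsilon+o(1).$$
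The min–max principle gives the eigenvalue statements.

The same inequalities show that, for large $N$, the projection onto the $d^2$ lowest eigenvectors is within $O(\varepsilon^{1/2})$ of $F$. On the sites $\le N/2$, the states supported in $F$ have exactly the same restrictions as the states supported in $F_0$. Since $\varepsilon$ is arbitrary, the last statement follows. ∎

**Proof of Theorem A(a).** Let $N$ exceed the range of $\Phi$. Up to a constant, $T_N$ is the sum of $H_-$, $H_N$ and a translate of $H_+$, acting on three tensor factors. The two outer operators together have ground state multiplicity $d$ and gap $\gamma(\Phi)$.

So, whenever $\lambda_{d^2}(T_N)-\lambda_1(T_N)<\gamma(\Phi)$,
$$\begin{aligned}\lambda_d(H_N)-\lambda_1(H_N)&=\lambda_{d^2}(T_N)-\lambda_1(T_N),\\ \lambda_{d+1}(H_N)-\lambda_1(H_N)&\ge\lambda_{d^2+1}(T_N)-\lambda_1(T_N).\end{aligned}\tag{13}$$
Lemma 11 now gives the spectral claims.

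For large $N$, the low-energy space of $T_N$ is the tensor product of $G_-$, the low-energy space of $H_N$, and a translate of $G_+$. By Lemma 11, the limit states on $\mathcal A_{>0}$ are exactly the density matrices on $G_+$. Distinct density matrices give distinct states, by irreducibility. The other edge is symmetric. ∎

**Lemma 12.** Let $\Phi_t$ be a $C^1$ path in $\mathcal U\cap\mathcal J_m$, on a compact interval, such that $\delta_{\Phi_t}$ is affine in $t$.

(a) Near each $t_0$ there are frames $\alpha_t$ for the ground states such that $\alpha_t(A)$, for local $A$, and the resolvent of the cut operator $T(t)$ are $C^1$ in norm.

(b) If $d_\pm(\Phi_t)$ are constant, the path is a $C^1$-equivalence.

*Proof.* Apply Proposition 4 near $t_0$, after rescaling the parameter, and compose with a frame at $t_0$. We obtain frames $\alpha_t$ such that $c\mathcal N/2\le K(t)\le C\mathcal N$. By (3), the operator $(1+\mathcal N)^{-1/2}K(t)(1+\mathcal N)^{-1/2}$ is $C^1$ in norm. The operators $\alpha_t(\tau_xV(t))$ are $C^1$ in norm, uniformly in $x$. This proves (a).

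By the min–max principle, each $\lambda_j(T(t))$ and each $\lambda_j(T_N(t))$ is locally Lipschitz in $t$, uniformly in $N$. If $d$ is constant, then $\gamma(\Phi_t)$ is continuous, so it has a positive minimum. By equicontinuity, the eigenvalue statements of Lemma 11 hold uniformly in $t$. Now (13) gives (b). ∎

## 8. Controlling the edges

**Boundary terms.** A translation-invariant interaction can create arbitrary boundary terms. Let $b_+\in\mathcal A_{[1,R]}$ and $b_-\in\mathcal A_{(-R,0]}$ be self-adjoint. Define $\Phi^b$ from $\Phi$ as follows, for every $x$:

- add $\tau_xb_+$ to the term on $[x+1,x+R]$, and subtract it from the term on $[x,x+R]$;
- add $\tau_xb_-$ to the term on $(x-R,x]$, and subtract it from the term on $(x-R,x+1]$.

The derivation is unchanged, so $\Phi^b\in\mathcal U$ whenever $\Phi\in\mathcal U$. For $N\ge R$ the sums telescope:
$$H_N(\Phi^b)=H_N(\Phi)+b_++\tau_Nb_-,\qquad H_\pm(\Phi^b)=H_\pm(\Phi)+b_\pm .$$
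Write $d_\pm(\Phi,b_\pm)$ for the resulting degeneracies. The two edges can be adjusted independently.

The next lemma restores an exact degeneracy after a small error. For a finite-rank projection $G$, let $\operatorname{Herm}(G)$ denote the self-adjoint operators on its range.

**Lemma 13.** Given $g,\Lambda>0$, there is $\eta>0$ with the following property. Let $G$ be a projection of rank $d$. Let $T_t\ge-\frac12$ be self-adjoint, with $R_t=(1+T_t)^{-1}$ of class $C^1$ in norm. Let $\iota_t$ be a $C^1$ family of linear maps from $\operatorname{Herm}(G)$ to bounded self-adjoint operators, with $\|\iota_t\|\le\Lambda$. Suppose that
$$\|(1-R_t)G\|\le\eta,\qquad G^\perp(1-R_t)G^\perp\ge gG^\perp,\qquad\|G\iota_t(X)G-X\|\le\eta\|X\| .$$
Then there is a $C^1$ path $X(t)$ such that $T_t+\iota_t(X(t))$ is nonnegative with a $d$-dimensional kernel. Moreover, $X(t)=0$ whenever $\dim\ker T_t=d$.

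*Proof.* For $\|X\|\le r$, with $r$ small, put $S=1-(1+T_t+\iota_tX)^{-1}$. Then $G^\perp SG^\perp\ge\frac g2G^\perp$ and $\|SG\|=O(\eta+r)$. Consider the Schur complement
$$f(t,X)=GSG-GSG^\perp(G^\perp SG^\perp)^{-1}G^\perp SG .$$
It vanishes if and only if $\dim\ker S=d$, and in that case $S\ge0$.

The derivative of $S$ in the direction $X'$ is $(1-S)\iota_t(X')(1-S)$. Hence
$$\|\partial_Xf-\mathrm{id}\|=O(\eta+r),\qquad \|f(t,0)\|=O(\eta),$$
with constants depending only on $g$ and $\Lambda$. Choose $r$ small and then $\eta$ much smaller. Then $X\mapsto X-f(t,X)$ is a contraction of the ball of radius $r$ into its interior. Its unique fixed point $X(t)$ is $C^1$ and has the stated properties. ∎

In the next lemma, $b$ and $b'$ denote local self-adjoint elements of $\mathcal A_{>0}$. Paths of such elements have a common finite support.

**Lemma 14.** Let $\Phi\in\mathcal U$ and $d\ge1$.

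(a) There is $b$ with $d_+(\Phi,b)=d$.

(b) Any two such elements are joined by a piecewise $C^1$ path of such elements.

(c) Let $\Phi_t$ be an affine path in $\mathcal U$, and let $d_+(\Phi_{t_0},b)=d$. Then near $t_0$ there is a $C^1$ path $b(t)$ with $b(t_0)=b$ and $d_+(\Phi_t,b(t))=d$.

The same statements hold for the other edge.

*Proof.* Local observables of $\mathcal A_{>0}$ are strongly dense in $B(\mathcal H_+)$. So for every finite-rank projection $G$ on $\mathcal H_+$ there is a linear map $\iota$ from $\operatorname{Herm}(G)$ to local self-adjoint observables with $G\iota(X)G=X$.

(a) Let $G$ be the ground state projection of $H_+$, and let $X\in\operatorname{Herm}(G)$ have a simple lowest eigenvalue. By first-order perturbation theory, $b^1=\varepsilon\iota(X)$ gives degeneracy one for small $\varepsilon>0$.

For general $d$, choose $\ell$ and a projection $P\in\mathcal A_{[1,\ell]}$ with a $d$-dimensional kernel. Put
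$$b=P+\tau_\ell b^1-\sum_{1\le\min X\le\ell}\Phi(X).$$
Up to a constant, $H_++b$ is the decoupled sum of $P$ and a translate of $H_++b^1$. Its ground state multiplicity is $d$.

(b) Let $T_0=H_++b$ and $T_1=H_++b'$. Adding scalars, we may assume that both have lowest eigenvalue $0$. Let $G_0,G_1$ be their kernel projections, and let $\gamma$ be a common gap.

*First we bring $G_0$ close to $G_1$.* Choose a self-adjoint operator $A$, with range in $\operatorname{ran}G_0+\operatorname{ran}G_1$, such that $e^{iA}G_0e^{-iA}=G_1$. This range lies in $\operatorname{Dom}H_+$. So $A'=A+i[T_0,A]$ is bounded, and
$$A=\int_0^\infty e^{-t}e^{-itT_0}A'e^{itT_0}dt .$$
By Kaplansky's theorem, there are uniformly bounded local self-adjoint $a_j'$ converging strongly to $A'$. Define $a_j$ by the same integral with $a_j'$ in place of $A'$. Then $a_j\to A$ strongly, and $i[T_0,a_j]=a_j'-a_j$ is uniformly bounded.

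By (L2), $a_j$ is almost local. By (L1), we may replace it by a local truncation and keep both the strong convergence and the uniform commutator bound.

The path $e^{isa_j}T_0e^{-isa_j}$, $0\le s\le1$, is isospectral. It differs from $H_+$ by a smooth path of local operators, whose norms are bounded uniformly in $j$. Also $e^{ia_j}G_0e^{-ia_j}\to G_1$ in norm. We may therefore assume that
$$\|G_0-G_1\|\le\varepsilon,\qquad\|T_0-T_1\|\le M,$$
where $T_1$, $M$ and $\gamma$ are fixed and $\varepsilon$ is as small as we like.

*Now we interpolate.* Put $T_t=(1-t)T_0+tT_1\ge0$ and $G=G_1$. Since $GT_0G=G(T_0-T_1)(G-G_0)$, we have
$$\|GT_tG\|\le M\varepsilon,\qquad T_t\ge\gamma(G^\perp-\varepsilon).$$
Let $R_t=(1+T_t)^{-1}$. From $(1-R_t)^2\le T_t$ we get $\|(1-R_t)G\|^2\le M\varepsilon$. Operator monotonicity of the inverse gives $G^\perp(1-R_t)G^\perp\ge\frac\gamma{2+\gamma}G^\perp$ for small $\varepsilon$.

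Lemma 13, with a fixed map $\iota$ for $G$, gives a local correction that vanishes at $t=0$ and $t=1$. This proves (b).

(c) By (a), choose $b^1_\pm$ with $d_\pm(\Phi_{t_0},b^1_\pm)=1$. By Lemma 12(a), the cut operator of $\Phi_t^{b^1}$ has a simple ground state for $t$ near $t_0$. In particular, $d_-(\Phi_t,b^1_-)=1$ there.

Let $T_t$ be the cut operator of $\Phi_t^{(b^1_-,b)}$, shifted by a constant so that $\lambda_1(T_{t_0})=0$. Let $G$ be the kernel projection of $T_{t_0}$. It has rank $d$, and its left tensor factor has rank one. So there is a linear map $\iota$ from $\operatorname{Herm}(G)$ to local self-adjoint elements of $\mathcal A_{>0}$ with $G\alpha_{t_0}(\iota X)G=X$.

By Lemma 12(a), the hypotheses of Lemma 13 hold near $t_0$ with $\iota_t=\alpha_t\circ\iota$. Put $b(t)=b+\iota(X(t))$. Then $d_-(\Phi_t,b_-^1)\,d_+(\Phi_t,b(t))=d$, which proves (c). ∎

**Proof of Theorem A(b).** The class $\mathcal U$ contains the on-site interaction $\Phi(\{x\})=q_x$. By Lemma 14(a), every pair $(d_-,d_+)$ occurs.

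*Sufficiency.* Suppose that $\Phi_0$ and $\Phi_1$ have the same pair $(d_-,d_+)$. Join them by the piecewise linear path $\Phi_t$ of Theorem B(b).

By Lemma 14(a), (c) and compactness, $[0,1]$ splits into finitely many closed intervals with the following property. On each of them, $\Phi_t$ is affine, and there are $C^1$ boundary terms $b_\pm(t)$ with $d_\pm(\Phi_t,b_\pm(t))=d_\pm$.

At each division point, hold $\Phi_t$ fixed and join the two choices of boundary terms by Lemma 14(b). At $t=0$ and $t=1$, join the boundary terms to $0$ in the same way. One value of $R$ accommodates all the boundary terms used.

This gives a continuous, piecewise $C^1$ path from $\Phi_0$ to $\Phi_1$ in $\mathcal U\cap\mathcal J_m$, for some $m$. On each piece the derivation is affine and $d_\pm$ are constant. By Lemma 12(b), the path is a $C^1$-equivalence.

*Necessity.* We use the argument of [BMNS]. Let $\Phi_t$ be a $C^1$-equivalence between two elements of $\mathcal U$. By part (a), for large $N$ the window $[0,\varepsilon_N]$ at each endpoint contains exactly the $d_-d_+$ lowest eigenvalues of that endpoint.

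By (F4), the spectral flow of $H_N(\Phi_t)$ maps one low-energy space onto the other. By (L2) and (L3), these flows and their inverses converge pointwise to an automorphism of $\mathcal A_{>0}$ and its inverse.

Hence the two sets of limit states in part (a) are affinely isomorphic. Their affine dimensions are $d_+(\Phi_0)^2-1$ and $d_+(\Phi_1)^2-1$, so $d_+(\Phi_0)=d_+(\Phi_1)$. The same argument applies to $d_-$. ∎
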